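\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem*{nota}{Notations and conventions}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}
\title[The conjectures of Adams and Kono--Yagita]{The conjectures of Adams and Kono--Yagita for simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55R40, 55N22, 57T10, 20J06}
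\keywords{classifying spaces, elementary abelian $p$-subgroups, Brown--Peterson cohomology, projective unitary groups, exceptional Lie groups}

\begin{abstract}
For every odd prime $p$ we determine the compact simple Lie groups $G$ for which the mod $p$ cohomology of $BG$ is detected by elementary abelian $p$-subgroups, as a conjecture of Adams predicts. Detection fails exactly for the groups $SU(n)/\mu_k$ with $p\mid k$ and $p^2\mid n$ and, when $p=3$, for $E_8$ and the adjoint form of $E_6$. In particular, it fails for $PU(n)$ if and only if $p^2\mid n$, which proves a conjecture of Fan together with its converse. The same groups are exactly the simple groups for which $BP^*(BG)$ has nonzero elements of odd degree. Thus the evenness conjecture of Kono and Yagita is false at every odd prime.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a compact Lie group and let $p$ be an odd prime. A standard way to study $H^*(BG;\Ff_p)$ is to restrict it to subgroups whose cohomology is known. When $G$ is connected and its integral cohomology has no $p$-torsion, Borel showed that restriction to a maximal torus loses no information. In general one uses the map
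\[
\Phi:H^*(BG;\Ff_p)\to\prod_E H^*(BE;\Ff_p),
\]
where $E$ runs over the conjugacy classes of maximal elementary abelian $p$-subgroups of $G$. Quillen \cite{Qui71} proved that $\ker\Phi$ is nilpotent, and Adams predicted more.

\begin{conj}[Adams, see \cite{VV05}]\label{conj:A}
If $G$ is connected, then $\Phi$ is injective.
\end{conj}

Kono and Yagita made two related conjectures, about Brown--Peterson cohomology and about the Milnor operations $Q_m$. They stated them for all primes.

\begin{conj}[{\cite[Conjectures 4(1) and 5]{KY93}}]\label{conj:KY}\leavevmode
\begin{enumerate}
\item $BP^{\odd}(BG)=0$.
\item If $G$ is connected and $x\in H^*(BG;\Ff_p)$ is a nonzero class of odd degree, then $Q_mx\ne0$ for all large $m$.
\end{enumerate}
\end{conj}

Conjecture \ref{conj:A} is known for $PU(p)$ \cite{KY93,VV05}, for the simply connected groups $F_4,E_6,E_7$ at $p=3$, and for $E_8$ at $p=5$ (see Theorem \ref{thm:known}). Fan \cite{Fan25} disproved it by constructing a nonzero element of $\ker\Phi$ of degree $2p^2(p-1)+3$ for $G=PU(p^2)$. He conjectured that it fails for $PU(n)$ whenever $p^2\mid n$ \cite[Conjecture 1.3]{Fan25}. Kameko \cite{Kam22} disproved Conjecture \ref{conj:KY}(2) at $p=2$. Kriz \cite{Kri97} found a finite group with Morava $K$-theory in odd degrees, but we know of no earlier counterexample to Conjecture \ref{conj:KY}(1).

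We settle all three conjectures for all simple groups at all odd primes.

\begin{thm}\label{thm:main}
Let $p$ be an odd prime and let $G$ be a compact connected Lie group with simple Lie algebra. The following are equivalent.
\begin{itemize}
\item[(a)] $\Phi$ is injective.
\item[(b)] $BP^{\odd}(BG)=0$.
\item[(c)] Every nonzero $x\in H^*(BG;\Ff_p)$ of odd degree has $Q_mx\neq0$ for all large $m$.
\item[(d)] The pair $(G,p)$ is none of the following:
\begin{itemize}
\item[(i)] $G=SU(n)/\mu_k$, where $k\mid n$, $p\mid k$ and $p^2\mid n$;
\item[(ii)] $G=E_8$ and $p=3$;
\item[(iii)] $G=PE_6$, the adjoint group of type $E_6$, and $p=3$.
\end{itemize}
\end{itemize}
\end{thm}

In the listed cases, the same classes contradict all three conjectures.

\begin{thm}\label{thm:odd}
In cases {\rm(i)--(iii)}, the Thom map $BP^d(BG)\to H^d(BG;\Ff_p)$ is nonzero for infinitely many odd $d$. For odd $d$, its image lies in $\ker\Phi$ and is annihilated by every $Q_m$.
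\end{thm}

\begin{cor}\label{cor:main}
Let $p$ be an odd prime and let $G$ be a compact connected Lie group.
\begin{enumerate}
\item For $G=PU(n)$, the map $\Phi$ is injective if and only if $p^2\nmid n$.
\item If $G$ is simply connected, then $\Phi$ is injective unless $p=3$ and $G$ has a factor $E_8$, in which case it is not.
\item If $G$ has trivial center, then $\Phi$ is injective if and only if no simple factor of $G$ is listed in {\rm(i)--(iii)}.
\end{enumerate}
\end{cor}

We do not compute $H^*(BG;\Ff_p)$. Instead we construct an odd class on the centralizer of an elementary abelian subgroup and push it forward to $BG$. In case (i) the centralizer is an extension of $(\Zz/p)^2$ by a torus. Case (ii) follows because $SU(9)/\mu_3$ is a centralizer in $E_8$. In case (iii) the centralizer has order $3^6$, so Conjecture \ref{conj:KY}(1) also fails for a finite group.

We do not determine the lowest degree in which $\ker\Phi$ is nonzero. The classification for arbitrary central products of simple groups and tori is left open, and we prove nothing at $p=2$.

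\subsection*{Organization of the paper}
Section \ref{sec:prelim} contains preliminaries, and Section \ref{sec:centralizer} shows that odd classes pass from a centralizer to the whole group. The odd classes are constructed in Section \ref{sec:SU} for $SU(n)/\mu_k$ and in Section \ref{sec:PE6} for $PE_6$. Section \ref{sec:good} contains the positive results. The theorems above are proved in Section \ref{sec:proof}.

\begin{nota}
Throughout, $p$ is an odd prime, $\omega=e^{2\pi i/p}$, and $\mu_k$ is the group of $k$th roots of unity. From now on $H^*(X)$ means $H^*(X;\Ff_p)$, and $\rho:BP^*(X)\to H^*(X)$ is the Thom map. For a $G$-space $X$ we write $H_G^*(X)$ and $BP_G^*(X)$ for the cohomology of $EG\times_GX$. The mod $p$ Euler class of a complex representation or bundle $R$ is $e(R)$, and the unit sphere of a representation is $S(R)$. The symbols $F_4,E_6,E_7,E_8$ denote simply connected compact groups.
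\end{nota}

\section{Odd classes and Gysin maps}\label{sec:prelim}

For a compact Lie group $G$, put
\[
\OO(G)=\rho\bigl(BP^{\odd}(BG)\bigr)\subset H^*(BG).
\]

\begin{lem}\label{lem:Q}
Let $x\in H^*(BG)$ have odd degree.
\begin{enumerate}
\item If $x\in\OO(G)$, then $Q_mx=0$ for all $m\geq0$.
\item If $\Phi(x)\neq0$, then $Q_mx\neq0$ for all large $m$.
\end{enumerate}
In particular, $\OO(G)\subset\ker\Phi$.
\end{lem}
\begin{proof}
The spectrum $BP$ has no mod $p$ cohomology in odd degrees, so $Q_m\rho=0$. This gives (1).

For (2), let $y\neq0$ be the restriction of $x$ to some $H^*(BE)=\Ff_p[\xi_1,\dots,\xi_r]\otimes\Lambda[a_1,\dots,a_r]$, where $\xi_i=\beta a_i$. Then $Q_my=\sum_i\xi_i^{p^m}\partial y/\partial a_i$. Some $\partial y/\partial a_i$ is nonzero because $y$ has odd degree. When $p^m>\deg y$, different summands have no monomial in common, so $Q_my\ne0$.
\end{proof}

The next lemma goes back to Duflot \cite{Duf81}.

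\begin{lem}\label{lem:Duflot}
Let $V$ be a central elementary abelian $p$-subgroup of a compact Lie group $C$, and let $R$ be a complex representation of $C$ with $R^V=0$. Then $e(R)$ is not a zero divisor in $H^*(BC)$.
\end{lem}
\begin{proof}
Multiplication $V\times C\to C$ induces a split injection $H^*(BC)\to H^*(BV)\otimes H^*(BC)$. It sends $e(R)$ to $e(R|_V)\otimes1$ plus terms of positive degree in the second factor. The class $e(R|_V)$ is a product of nonzero linear forms in the polynomial generators, so it is not a zero divisor in $H^*(BV)$. Now compare terms of lowest degree in the second factor.
\end{proof}

We shall use Gysin maps in the following standard form. Let $X$ be a closed $G$-manifold of dimension $d$ with a stably complex equivariant tangent bundle. The projection $q:EG\times_GX\to BG$ has Gysin maps $q_!$ of degree $-d$ in both $BP^*$ and $H^*$. They commute with $\rho$ and with pullback, and they satisfy the projection formula. When $X=S(\lambda)$ for a character $\lambda$, the map $q_!$ is the one in the Gysin sequence of the circle bundle $q$.

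\section{Passing from a centralizer to the whole group}\label{sec:centralizer}

Injectivity of $\Phi$ is inherited by centralizers of elementary abelian $p$-subgroups. This is a known consequence of the exactness of Lannes' functor $T$ and of \cite[Th\'eor\`eme 3.4.5]{Lan92}. We need an analogue for $\OO(G)$, which we prove directly in the spirit of Benson's transfer argument \cite{Ben93}.

\begin{prop}\label{prop:up}
Let $V\neq1$ be an elementary abelian $p$-subgroup of a compact Lie group $G$, and let $C=C_G(V)$. If $\OO(C)\neq0$, then $\OO(G)$ is nonzero in infinitely many degrees.
\end{prop}
\begin{proof}
Let $X=G/C$, with base point $x_0$. The complexification of $T_{x_0}X$ is the sum of the nontrivial weight spaces of $V$ in the complexified Lie algebra of $G$. No nontrivial character of $V$ is real, since $p$ is odd. Choosing one character from each conjugate pair gives $X$ a $G$-invariant almost complex structure. Hence $\pi:BC=EG\times_GX\to BG$ has Gysin maps of even degree, and $\pi_!\OO(C)\subset\OO(G)$.

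Take a faithful unitary representation $R$ of $G$ and write $R=\bigoplus_\lambda R_\lambda$ as a sum of weight spaces of $V$. Then $C$ is the set of $g\in G$ that preserve every $R_\lambda$. Let $\RR_\lambda$ be the $G$-equivariant bundle on $X$ whose fiber over $gC$ is $gR_\lambda\subset R$. Regard $X$ as a $C$-manifold and form the $C$-equivariant bundle
\[
\NN=\bigoplus_{\lambda\neq\mu}\Hom(\RR_\lambda,R_\mu).
\]
Inclusion into $R$ followed by orthogonal projection onto $R_\mu$ defines an invariant section of $\NN$ that vanishes only at $x_0$. So $e(\NN)\in H_C^*(X)$ restricts to zero on $X\setminus\{x_0\}$. Therefore $e(\NN)=i_!\epsilon$ for some $\epsilon\in H^*(BC)$, where $i$ is the inclusion of $x_0$. Restricting to $x_0$ gives
\[
e(\NN_{x_0})=\epsilon\cdot e(T_{x_0}X).
\]
The group $V$ has no nonzero fixed vector in $\NN_{x_0}$. By Lemma \ref{lem:Duflot}, $\epsilon$ is not a zero divisor.

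Let $j:H^*(BC)=H_G^*(X)\to H_C^*(X)$ be the restriction, so that $i^*j$ is the identity. Let $\pi':EC\times_CX\to BC$ be the projection. It is the pullback of $\pi$ along $\pi$, so $\pi'_!j=\pi^*\pi_!$. By the splitting principle,
\[
e(\NN)=\sum_k\pi'^*(a_k)\,j(h_k),
\]
where $a_k,h_k\in H^*(BC)$ are homogeneous polynomials in the Chern classes of the $R_\lambda$. For a nonzero homogeneous $u\in\OO(C)$ we obtain
\[
0\neq\epsilon u=\pi'_!\bigl(e(\NN)\,j(u)\bigr)=\sum_ka_k\,\pi^*\pi_!(h_ku).
\]
Thus some $\pi_!(h_ku)$ is nonzero. It lies in $\OO(G)$ because Chern classes lift to $BP^*$, and its degree is at least $\deg u-\dim X$.

Finally, by Lemma \ref{lem:Duflot} we may multiply $u$ by any power of $e(\bigoplus_{\lambda\neq1}R_\lambda)$. So $\deg u$ can be taken arbitrarily large.
\end{proof}

\section{The groups $SU(n)/\mu_k$}\label{sec:SU}

The aim of this section is the following statement.

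\begin{prop}\label{prop:SU}
Let $G=SU(n)/\mu_k$ with $k\mid n$, $p\mid k$ and $p^2\mid n$. There is an elementary abelian $p$-subgroup $V\neq1$ of $G$ such that $\OO(C_G(V))$ is nonzero in degree $4p+1$.
\end{prop}

The proof combines a topological lemma with an algebraic one. The first was suggested by products with negative Tate cohomology \cite{BC92}, although it does not use them.

\begin{lem}\label{lem:Gysin}
Let $N$ be an extension of $Q=(\Zz/p)^2$ by a torus $T$. Let $\lambda_1,\lambda_2$ generate the character group of $Q$, and put $\xi_i=e(\lambda_i)\in H^2(BN)$. Suppose that $\gamma\in BP^{2d}(BN)$ restricts to zero on $BT$ and that $\rho(\gamma)^2$ is not in the ideal $(\xi_1,\xi_2)$ of $H^*(BN)$. Then $\OO(N)$ is nonzero in degree $4d-3$.
\end{lem}
\begin{proof}
Consider the circle bundles
\[
Y_2=EN\times_N\bigl(S(\lambda_1)\times S(\lambda_2)\bigr)\xrightarrow{q_2}Y_1=EN\times_NS(\lambda_1)\xrightarrow{q_1}BN.
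\]
The space $Y_2$ also fibers over the two-dimensional torus $\Sigma=(S(\lambda_1)\times S(\lambda_2))/Q$, with fiber $BT$. Give $\Sigma$ its usual cell structure, and let $Y'\subset Y_2$ be the part lying over the $1$-skeleton. The group $BP^{2d}(Y',BT)\cong BP^{2d-1}(BT)^{\oplus2}$ is zero, so $\gamma$ vanishes on $Y'$. It also vanishes over any open disc in $\Sigma$. Now $\Sigma$ is covered by an open disc and a regular neighborhood of the $1$-skeleton. Hence $\gamma^2$ vanishes on $Y_2$.

By the Gysin sequence of $q_2$, there is $w\in BP^{4d-2}(Y_1)$ whose product with the $BP$ Euler class of $\lambda_2$ is $q_1^*\gamma^2$. We claim that $\rho(q_{1!}w)\in H^{4d-3}(BN)$ is nonzero. Otherwise the mod $p$ Gysin sequence of $q_1$ gives $\rho(w)=q_1^*w'$ for some $w'$. Then $\rho(\gamma)^2-\xi_2w'$ lies in $\ker q_1^*=(\xi_1)$, contrary to the hypothesis.
\end{proof}

Let $P=\Ff_p[\xi_1,\xi_2,\eta_1,\eta_2]$, graded by polynomial degree. Let $U$ be the additive group of symmetric $2\times2$ matrices over $\Ff_p$, acting on $P$ by $\xi\mapsto\xi$ and $\eta\mapsto\eta+S\xi$ for $S\in U$. Put
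\[
n_i=\eta_i^p-\xi_i^{p-1}\eta_i,\qquad F=\xi_1n_1+\xi_2n_2.
\]

\begin{lem}\label{lem:invariants}
$F^2\notin\xi_1P^U+\xi_2P^U$.
\end{lem}
\begin{proof}
Division with remainder by $n_1$ and $n_2$ shows that the invariants of the diagonal matrices form the polynomial ring $\Ff_p[\xi_1,\xi_2,n_1,n_2]$. Let $u\in P^U$ be homogeneous of degree $2p+1$. Since $2p+1<3p$, we can write
\[
u=An_1^2+Bn_1n_2+Cn_2^2+(\text{terms of degree at most $1$ in }n_1,n_2),
\]
where $A,B,C$ are linear forms in $\xi_1,\xi_2$.

The matrix $S=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ sends $n_1$ to $n_1+\xi_2D$ and $n_2$ to $n_2-\xi_1D$, where $D=\xi_2^{p-1}-\xi_1^{p-1}$. Comparing the coefficients of $n_1$ and $n_2$ in $Su=u$ gives
\[
2A\xi_2=B\xi_1,\qquad B\xi_2=2C\xi_1.
\]
So $\xi_1\xi_2$ divides the linear form $B$. Hence $B=0$, and then $A=C=0$.

Thus every element of $\xi_1P^U+\xi_2P^U$ of degree $2p+2$ has degree at most $1$ in $n_1,n_2$. But $F^2$ has degree $2$ in these variables.
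\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:SU}]
Write $n=p^2m$ and $Q=\Ff_p^2$. Index a basis of $\Cc^n$ as $e_{x,j}$, with $x\in Q$ and $1\leq j\leq m$. For $q\in Q$ and a polynomial function $\phi:Q\to\Ff_p$ of degree at most $2$, define
\[
\sigma_qe_{x,j}=e_{x+q,j},\qquad\tau_\phi e_{x,j}=\omega^{\phi(x)}e_{x,j}.
\]
For $\ell\in\Ff_p^2$, we write $\tau_\ell$ for the case $\phi(x)=\ell\cdot x$. Let $d_i$ multiply the vectors $e_{x,i}$ by $\omega$ and fix the other basis vectors. All these matrices lie in $SU(n)$. For $\tau_\phi$ this holds because $\sum_x\phi(x)=0$ when $\deg\phi<2(p-1)$. They satisfy
\begin{equation}\label{eq:comm}
\tau_\ell\sigma_q=\omega^{\ell\cdot q}\sigma_q\tau_\ell.
\end{equation}

Let $V\subset G$ be generated by the images of the $\tau_\ell$ and the $d_i$. Let $T\subset G$ be the image of the diagonal torus. We claim that $N=C_G(V)$ equals $T\rtimes Q$, where $Q$ consists of the $\sigma_q$.

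Since $\mu_p\subset\mu_k$, \eqref{eq:comm} shows that $T\rtimes Q\subset N$. Conversely, let $g\in SU(n)$ represent an element of $N$. Conjugation by $g$ multiplies each $\tau_\ell$ and each $d_i$ by a scalar, which must lie in $\mu_p$. For $d_i$ the scalar is $1$, because $d_i$ has fewer than $p$ distinct eigenvalues. For $\tau_\ell$ the scalar is a character of $\ell$. So by \eqref{eq:comm}, some $\sigma_q^{-1}g$ commutes with all $\tau_\ell$ and all $d_i$. The joint eigenspaces of these matrices are the coordinate lines, so $\sigma_q^{-1}g$ is diagonal. This proves the claim.

Let $\chi:BN\to BPU(n)\to K(\Zz,3)$ classify the pullback of the central extension $U(n)\to PU(n)$. By Tamanoi \cite{Tam97}, the class $\beta P^1\iota\in H^{2p+2}(K(\Zz,3))$, where $\iota$ is the fundamental class, is in the image of $\rho$. Pull a lift back along $\chi$ to obtain $\gamma\in BP^{2p+2}(BN)$. Since $H^3(BT;\Zz)=0$, the class $\gamma$ restricts to zero on $BT$. By Lemma \ref{lem:Gysin}, it remains to show that $\rho(\gamma)^2\notin(\xi_1,\xi_2)$, where $\xi_1,\xi_2$ come from the coordinate characters of $Q$.

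The elements $\sigma_q\tau_\ell$ form a subgroup $E\cong(\Zz/p)^4$ of $N$. We have
\[
H^*(BE)=P\otimes\Lambda[a_1,a_2,b_1,b_2],
\]
where $a_i$ and $b_i$ are the coordinates $q_i$ and $\ell_i$, and $\xi_i=\beta a_i$, $\eta_i=\beta b_i$. By \eqref{eq:comm}, the preimage of $E$ in $U(n)$ has cocycle $\omega^{\ell\cdot q'}$. So $\chi$ restricts to $\pm\beta(a_1b_1+a_2b_2)$, and, as in \cite{Gu23,Fan25},
\[
\rho(\gamma)|_E=\pm\beta P^1\beta(a_1b_1+a_2b_2)=\pm F.
\]
For $S\in U$ and $\phi(x)=\frac12x\cdot Sx$, we compute
\[
\tau_\phi(\sigma_q\tau_\ell)\tau_\phi^{-1}=\omega^{\phi(q)}\sigma_q\tau_{\ell+Sq}.
\]
Thus $\tau_\phi\in N$ normalizes $E$ and acts on $P$ as $S$ does. Restriction to $E$, followed by reduction modulo the $a_i$ and $b_i$, is therefore a ring homomorphism $H^*(BN)\to P^U$. It sends $\rho(\gamma)^2$ to $F^2$, and Lemma \ref{lem:invariants} completes the proof.
\end{proof}

\section{The group $PE_6$}\label{sec:PE6}

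In this section $p=3$, and $ij$ runs over the three pairs $12,23,31$. We prove the following.

\begin{prop}\label{prop:PE6}
There is an elementary abelian $3$-subgroup $V\neq1$ of $PE_6$ such that $\OO(C_{PE_6}(V))$ is nonzero in degree $9$.
\end{prop}

\subsection{A finite centralizer}
Let $\Gamma$ be the set of pairs $(x,z)$, with $x=(x_1,x_2,x_3)$ and $z=(z_{12},z_{23},z_{31})$ in $\Ff_3^3$, under the product
\[
(x,z)(x',z')=(x+x',\,z+z'+x\wedge x'),\qquad(x\wedge x')_{ij}=x_ix_j'-x_jx_i'.
\]
This group has order $3^6$ and exponent $3$. It is presented by three generators of order $3$ whose commutators are central. Its center $Z=\{(0,z)\}$ has these commutators as a basis. The centralizer of a noncentral element $(x,z)$ is the elementary abelian group
\[
E_x=\{(tx,z'):t\in\Ff_3,\ z'\in\Ff_3^3\}.
\]

The subgroup in the next lemma is Alekseevskii's Jordan subgroup \cite{Ale74} (see also \cite[Section 8]{AGMV08}). We include a verification.

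\begin{lem}\label{lem:Jordan}
There is a subgroup $V\cong(\Zz/3)^3$ of $PE_6$ whose centralizer is isomorphic to $\Gamma$.
\end{lem}
\begin{proof}
The complex group $E_6(\Cc)$ is the stabilizer of the cubic form
\[
\det X_1+\det X_2+\det X_3-\tr(X_1X_2X_3)
\]
on triples of $3\times3$ matrices. The form is preserved by the cyclic shift $\nu$ and by $SU(3)^3$, acting by $X_i\mapsto A_iX_iA_{i+1}^{-1}$. Choose the compact form $E_6$ to contain these transformations. The image of $SU(3)^3$ in $PE_6$ is
\[
K=SU(3)^3/\{(\omega^a,\omega^b,\omega^c):a+b+c\equiv0\bmod3\},
\]
and $\nu$ permutes its three factors cyclically.

As a representation of $SU(3)^3$, the quotient $\mathfrak e_6(\Cc)/\mathfrak{sl}_3(\Cc)^3$ is the sum of $\Cc^3\otimes\Cc^3\otimes\Cc^3$ and its dual. Centralizers of elements of $E_6$ are connected, so the centralizer of $r=(\omega,1,1)$ in $E_6$ is the image of $SU(3)^3$. Taking commutators with $r$ embeds $C_{PE_6}(r)/K$ in the center $\Zz/3$ of $E_6$. Since $\nu$ centralizes $r$ in $PE_6$, we get $C_{PE_6}(r)=K\rtimes\langle\nu\rangle$.

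Let $\sigma\in SU(3)$ be a cyclic permutation matrix and let $\tau=\mathrm{diag}(1,\omega,\omega^2)$. Put $s=(\sigma,\sigma,\sigma)$, $t=(\tau,\tau,\tau)$ and $V=\langle r,s,t\rangle\subset K$. Then $V\cong(\Zz/3)^3$, and $\nu$ centralizes $V$. A triple $(A_1,A_2,A_3)$ centralizes $V$ in $K$ exactly when each $A_i$ lies in the group $\langle\sigma,\tau\rangle$ of order $27$ and $A_1A_2A_3$ is scalar. Hence $C_{PE_6}(V)$ has order $3\cdot(27^2\cdot3/9)=3^6$.

This centralizer contains the elements $g=(\sigma,\sigma^{-1},1)$, $h=(\tau,\tau^{-1},1)$ and $\nu$, all of order $3$. Their commutators are
\[
[g,h]=r^{\pm1},\qquad[\nu,g]=s^{\pm1},\qquad[\nu,h]=t^{\pm1},
\]
and these form a basis of the central subgroup $V$. So there is a homomorphism $\Gamma\to C_{PE_6}(V)$ that is injective on $Z$. It is therefore injective, and it is bijective by comparison of orders.
\end{proof}

\subsection{A class of degree six}
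For $g=(x,z)$ and $g'=(x',z')$ in $\Gamma$, put
\[
W_{ij}(g,g')=x_iz_{ij}'+x_i^2x_j'+x_ix_i'x_j'-(x_j^2x_j'+x_jx_j'^2).
\]
The coboundaries of the first three terms, evaluated on $(g,g',g'')$, are
\[
x_i(x_i'x_j''-x_j'x_i''),\qquad-2x_ix_i'x_j'',\qquad x_i(x_i'x_j''+x_j'x_i'').
\]
They add up to zero, and the term in parentheses is a cocycle. So $W_{ij}$ defines a class in $H^2(B\Gamma)$. These are versions of the Massey product classes of the Heisenberg group studied by Leary \cite{Lea92}.

Let $a_i\in H^1(B(\Gamma/Z))$ and $b_{ij}\in H^1(BZ)$ be the coordinates $x_i$ and $z_{ij}$.

\begin{lem}\label{lem:kappa}
The class $\kappa=W_{12}W_{23}W_{31}\in H^6(B\Gamma)$ restricts to zero on every $E_x$. In the spectral sequence of $BZ\to B\Gamma\to B(\Gamma/Z)$, it lies in filtration $3$ and is represented by $\pm a_1a_2a_3\otimes b_{12}b_{23}b_{31}$.
\end{lem}
\begin{proof}
On $E_x$ the coordinates $t$ and $z_{ij}$ are homomorphisms. Call their classes $a$ and $b_{ij}$, and let $\xi$ be the class of the cocycle $t^2t'+tt'^2$. Substituting in the definition of $W_{ij}$ and using $x_j^3=x_j$ gives
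\begin{equation}\label{eq:W}
W_{ij}|_{E_x}=x_i\,ab_{ij}+(x_i^2-1)x_j\,\xi.
\end{equation}
This is a multiple of $a$ if $x_i\neq0$, and it is zero if $x_i=x_j=0$. If two coordinates of $x$ are nonzero, then $\kappa|_{E_x}$ is a multiple of $a^2=0$. Otherwise two coordinates are zero, and one factor of $\kappa|_{E_x}$ vanishes.

The class $W_{ij}$ vanishes on $Z$, so it is represented by an element of $E_2^{1,1}=H^1(B(\Gamma/Z))\otimes H^1(BZ)$. By naturality and \eqref{eq:W}, this element restricts to $x_ia\otimes b_{ij}$ for every $x\neq0$. Hence it is $a_i\otimes b_{ij}$, and the second assertion follows by multiplicativity.
\end{proof}

\subsection{A class of degree nine}
We construct an element of $\OO(\Gamma)$ and show that it is nonzero by pairing it with $\kappa$.

\begin{proof}[Proof of Proposition \ref{prop:PE6}]
By Lemma \ref{lem:Jordan} it suffices to treat $\Gamma$. Let $\lambda_i(x,z)=\omega^{x_i}$, and put
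\[
\TT=S(\lambda_1)\times S(\lambda_2)\times S(\lambda_3),\qquad q:Y=E\Gamma\times_\Gamma\TT\to B\Gamma.
\]
Every isotropy group of $\TT$ equals $Z$, so $Y$ fibers over the $3$-torus $\TT/\Gamma$ with fiber $BZ$. In the integral Serre spectral sequence, the only possible differential on $H^2(BZ;\Zz)$ lands in $H^3(\TT/\Gamma;\Zz)\cong\Zz$. It is zero because its source is finite. Hence there are line bundles $L_{ij}$ on $Y$ that restrict on $BZ$ to the characters $z\mapsto\omega^{z_{ij}}$. Using $BP$ Chern classes, put
\[
\psi=c_1(L_{12})^2c_1(L_{23})^2c_1(L_{31})^2\in BP^{12}(Y),\qquad\theta=\rho(q_!\psi)\in\OO(\Gamma).
\]
The class $\theta$ has degree $9$. We show that $\theta\neq0$.

The coordinates $(x_i,x_j,z_{ij})$ define a quotient of $\Gamma$ that is a Heisenberg group of order $27$. This gives a $3$-dimensional representation $R_{ij}$ of $\Gamma$ on which $Z$ acts by $\omega^{z_{ij}}$. The group $Z$ acts freely on
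\[
\Ss=S(R_{12})\times S(R_{23})\times S(R_{31}).
\]
So $\Gamma$ acts freely on $\Ss\times\TT$, and $X=(\Ss\times\TT)/\Gamma$ is a closed oriented $18$-manifold with a map to $Y$. It fibers over $\TT/\Gamma$ with fiber $\Ss/Z=(S^5/\mu_3)^3$, and this fibration maps to the one in Lemma \ref{lem:kappa}.

The class $a_1a_2a_3$ pulls back to a generator of $H^3(\TT/\Gamma)$. The product of the three classes $b_{ij}(\beta b_{ij})^2$ generates $H^{15}(\Ss/Z)$. By Lemma \ref{lem:kappa}, the pullback of $\kappa\,\rho(\psi)$ to $X$ is therefore represented by a generator of $E_2^{3,15}\cong H^{18}(X)$. That is,
\begin{equation}\label{eq:integral}
\int_X\kappa\,\rho(\psi)\neq0.
\end{equation}

Let $\Ss'\subset\Ss$ be the set of points with nontrivial isotropy group. An isotropy group meets $Z$ trivially. So it is abelian, hence contained in some $E_x$, and hence of order at most $3$. Thus $\Ss'$ is the disjoint union of the fixed submanifolds $\Ss^D$, where $D$ runs over the noncentral subgroups of order $3$. The normalizer of such a $D$ is its centralizer, which is some $E_x$. Consequently $E\Gamma\times_\Gamma\Ss'$ is a disjoint union of spaces $E\Gamma\times_{E_x}\Ss^D$, and $\kappa$ vanishes on it by Lemma \ref{lem:kappa}. So the pullback of $\kappa$ to $H^6_\Gamma(\Ss)$ lifts to a class
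\[
\tilde\kappa\in H^6_\Gamma(\Ss,\Ss')\cong H^6_c(M),
\]
where $M=(\Ss\setminus\Ss')/\Gamma$ is an oriented $15$-manifold and $H_c^*$ denotes cohomology with compact supports.

The open subset $X^\circ=((\Ss\setminus\Ss')\times\TT)/\Gamma$ of $X$ is the pullback of the bundle $q$ to $M$. The class $q^*\tilde\kappa\in H^6_c(X^\circ)$ maps to the pullback of $\kappa$ in $H^6(X)$. The projection formula now gives
\[
\int_X\kappa\,\rho(\psi)=\int_{X^\circ}q^*\tilde\kappa\cdot\rho(\psi)=\pm\int_M\tilde\kappa\cdot\theta.
\]
By \eqref{eq:integral}, $\theta\neq0$.
\end{proof}

\section{Groups that satisfy the conjectures}\label{sec:good}

Call a compact Lie group $G$ \emph{good} if $\Phi$ is injective and $BP^{\odd}(BG)=0$. We start from the following known results, in which $P(1)$ is the spectrum $BP/p$.

\begin{thm}\label{thm:known}\leavevmode
\begin{enumerate}
\item The map $\Phi$ is injective for $PU(p)$ \cite[Theorem A]{VV05}, for $F_4$ at $p=3$ \textup(Broto, see \cite[Section 1]{VV05}\textup), and for $E_6,E_7$ at $p=3$ and $E_8$ at $p=5$ \cite[Theorem 5.1]{KY08}.
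\item For $G=PU(p)$, for $G=F_4,E_7$ at $p=3$, and for $G=E_8$ at $p=5$, both $BP^*(BG)$ and $P(1)^*(BG)$ vanish in odd degrees \cite{KY08}.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:formal}\leavevmode
\begin{enumerate}
\item A compact connected Lie group whose integral cohomology has no $p$-torsion is good.
\item If $D\subset G$ is a finite central subgroup of order prime to $p$, then $G$ is good if and only if $G/D$ is good.
\item If $H\subset G$ is a good closed subgroup and the Euler characteristic of $G/H$ is prime to $p$, then $G$ is good.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), $H^*(BG;\Zz_{(p)})$ is free and concentrated in even degrees, and $H^*(BG)$ injects into the cohomology of a maximal torus $T$ \cite{Bor61}. Moreover, $H^*(BT)$ injects into the cohomology of the $p$-torsion subgroup of $T$.

In (2), $BG\to B(G/D)$ is a $\Zz_{(p)}$-homology isomorphism, and the elementary abelian $p$-subgroups of the two groups correspond.

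In (3), the Becker--Gottlieb transfer \cite{BG75} shows that restriction to $BH$ is injective in both $H^*$ and $BP^*$.
\end{proof}

The remaining arguments stratify a representation, as Vistoli did for $PU(p)$ \cite{Vis07}. For detection we also use the observation of Atiyah and Bott \cite{AB83} that such a stratification is well behaved when the normal Euler classes are not zero divisors.

\begin{lem}\label{lem:even}
Let $W\neq0$ be a complex representation of $G$. Suppose that $W\setminus0$ is the disjoint union of $G$-invariant complex submanifolds $W_1,\dots,W_s$, that each $W_{\geq r}=W_r\cup\dots\cup W_s$ is open, and that $BP_G^{\odd}(W_r)=0$ for all $r$. Then $BP^{\odd}(BG)=0$.
\end{lem}
\begin{proof}
The Gysin sequences of the closed submanifolds $W_r\subset W_{\geq r}$ give $BP_G^{\odd}(W\setminus0)=0$.

Put $O_j=W^{\oplus j}\setminus0$. The open subset $O_j\times W$ of $O_{j+1}$ has complement $0\times(W\setminus0)$. By the Thom isomorphism, $BP_G^*(O_{j+1},O_j\times W)$ vanishes in odd degrees. By induction, $BP_G^{\odd}(O_j)=0$ for all $j$, and each restriction $BP_G^*(O_{j+1})\to BP_G^*(O_j)$ is onto. The union of the $O_j$ is contractible, so the Milnor exact sequence gives $BP^{\odd}(BG)=0$.
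\end{proof}

\begin{prop}\label{prop:Gk}
For every $k\geq0$, the quotient $G_k=(U(p)\times U(k))/S^1$ by the diagonal subgroup of scalars is good.
\end{prop}
\begin{proof}
We use induction on $k$. The group $G_0=PU(p)$ is good by Theorem \ref{thm:known}.

Let $k\geq1$, and let $G=G_k$ act on $W=\Hom(\Cc^p,\Cc^k)$ by $(A,B)X=BXA^{-1}$. For $0\leq r\leq\min(p,k)$, let $W_r$ be the set of maps of rank $r$. By polar decomposition, $W_r$ deformation retracts equivariantly onto the set of partial isometries of rank $r$. This set is a single orbit $G/L_r$, where
\[
L_r=\bigl(U(r)\times U(p-r)\times U(k-r)\bigr)/S^1.
\]
The normal representation of $W_r$ is $\Hom(\Cc^{p-r},\Cc^{k-r})$. Let $e_r\in H^*(BL_r)$ be its Euler class. The central element $v_r=(I,I,\omega I)$ of $L_r$ acts on this representation by $\omega$. So by Lemma \ref{lem:Duflot}, $e_r$ is not a zero divisor. (If the representation is zero, then $e_r=1$.)

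Each $L_r$ with $r\geq1$ is good. If $r=p$, then $L_r=G_{k-p}$ and the inductive hypothesis applies. If $0<r<p$, then $L_r$ is the quotient of $SU(r)\times U(p-r)\times U(k-r)$ by a central subgroup of order $r$, and Lemma \ref{lem:formal} applies. Lemma \ref{lem:even} now gives $BP^{\odd}(BG)=0$.

Suppose that $\ker\Phi\neq0$, and let $x$ be a nonzero homogeneous element of it of least degree. For $r\geq1$, the class $x$ vanishes on $BL_r$ because $L_r$ is good. We claim that $x$ vanishes in $H^*_G(W_{\geq r})$ for all $r\geq1$, and argue by descending induction on $r$. If $x$ vanishes on $W_{>r}$, the Gysin sequence shows that $x|_{W_{\geq r}}=i_!u$ for some $u\in H^*(BL_r)$, where $i$ is the inclusion of $W_r$. Restricting to $W_r$ gives $e_ru=0$, so $u=0$. This proves the claim.

Thus $x$ vanishes on $W\setminus0$, and so $x=e_0u$ for some nonzero $u\in H^*(BG)$ of smaller degree. Every maximal elementary abelian $p$-subgroup $E$ of $G$ contains the central element $v_0$. By Lemma \ref{lem:Duflot}, $e_0|_E$ is not a zero divisor, so $u|_E=0$. Hence $u\in\ker\Phi$, contrary to the choice of $x$.
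\end{proof}

\begin{cor}\label{cor:PU}
If $p\mid n$ and $p^2\nmid n$, then $PU(n)$ is good.
\end{cor}
\begin{proof}
The quotient $PU(n)/G_{n-p}$ is a Grassmannian with Euler characteristic $\binom np\equiv n/p\not\equiv0\pmod p$. Apply Proposition \ref{prop:Gk} and Lemma \ref{lem:formal}(3).
\end{proof}

For $E_6$, we deduce evenness from the case of $F_4$.

\begin{lem}\label{lem:E6}
The group $E_6$ is good at $p=3$.
\end{lem}
\begin{proof}
By Theorem \ref{thm:known}(1) we need only prove evenness. It is enough to do this for $E_6\times S^1$, which has $E_6$ as a retract.

Let $E_6(\Cc)\times\Cc^\times$ act on the $27$-dimensional exceptional Jordan algebra, with $\Cc^\times$ acting by scalars. Classically, $E_6(\Cc)$ is transitive on the elements of rank $1$, on those of rank $2$, and on those of norm $1$. The stabilizers are $\Cc^{16}\rtimes Spin_{10}(\Cc)$, $\Cc^{16}\rtimes Spin_9(\Cc)$ and $F_4(\Cc)$. So the product group has three nonzero orbits. The maximal compact subgroups of their stabilizers are $F_4\times\mu_3$ and quotients of $Spin(10)\times S^1$ and $Spin(9)\times S^1$ by central $2$-groups. The last two are good by Lemma \ref{lem:formal}.

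Since $P(1)^{\odd}(BF_4)=0$, multiplication by $3$ is injective on $BP^*(BF_4)$. So multiplication by the $3$-series $[3](y)=3y+\cdots$ is injective on $BP^*(BF_4\times BS^1)=BP^*(BF_4)[[y]]$. The Gysin sequence of $B\mu_3\to BS^1$ then gives $BP^{\odd}(BF_4\times B\mu_3)=0$. Now apply Lemma \ref{lem:even} to the three orbits.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
In cases (i) and (iii), Propositions \ref{prop:SU} and \ref{prop:PE6}, combined with Proposition \ref{prop:up}, show that $\OO(G)$ is nonzero in infinitely many degrees.

The group $E_8$ has an element of order $3$ whose centralizer is $SU(9)/\mu_3$ (see \cite{BdS49} or \cite[Section 8]{AGMV08}). This centralizer belongs to case (i) for $p=3$. So a second application of Proposition \ref{prop:up} settles case (ii).

The last assertion of the theorem is Lemma \ref{lem:Q}.
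\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If (d) fails, then (a), (b) and (c) all fail by Theorem \ref{thm:odd}. By Lemma \ref{lem:Q}(2), (a) implies (c). It remains to show that (d) implies that $G$ is good. Write $G=\widetilde G/D$, with $\widetilde G$ simply connected.

Suppose first that $|D|$ is prime to $p$. By Lemma \ref{lem:formal}(2) we may assume that $G=\widetilde G$. By \cite{Bor61}, the integral cohomology of $G$ has $p$-torsion only for $F_4,E_6,E_7,E_8$ at $p=3$ and for $E_8$ at $p=5$. The pair $(E_8,3)$ is excluded by (d). The other four pairs are good by Theorem \ref{thm:known} and Lemma \ref{lem:E6}. All remaining groups are good by Lemma \ref{lem:formal}(1).

Now suppose that $p$ divides $|D|$. Since $p$ is odd, either $(G,p)=(PE_6,3)$, which is excluded by (d), or $G=SU(n)/\mu_k$ with $p\mid k$. In the second case (d) gives $p^2\nmid n$. The kernel of $G\to PU(n)$ then has order $n/k$, which is prime to $p$. So $G$ is good by Corollary \ref{cor:PU} and Lemma \ref{lem:formal}(2).
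\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) is the case $k=n$ of Theorem \ref{thm:main}. In (2) and (3), $G$ is a direct product of simple groups. A maximal elementary abelian $p$-subgroup of a direct product is a product of maximal elementary abelian $p$-subgroups of the factors. By the K\"unneth theorem, $\Phi$ is injective for $G$ if and only if it is injective for each factor. Now apply Theorem \ref{thm:main}.
\end{proof}

\end{document}
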